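\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\G}{\mathcal G}

\title{Lattice actions on surfaces by homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be a finite index subgroup of $SL(n,\Z)$ with $n\ge4$. We prove that every action of $\G$ by homeomorphisms on the plane, or on a compact surface other than the sphere and the projective plane, has finite image. This is the topological form of Zimmer's conjecture for these groups and surfaces, in the full conjectured range of $n$. No differentiability and no invariant measure are assumed. On the two remaining surfaces we reach the same conclusion for actions with a finite orbit.
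\end{abstract}

\section{Introduction and notation}

Zimmer's program predicts that a finite index subgroup of $SL(n,\Z)$ acts on a compact manifold of dimension less than $n-1$ only through a finite group. The prediction is also made for actions by homeomorphisms (see \cite{Ye}). For surfaces it concerns $n\ge4$, and the projective action of $SL(3,\Z)$ shows that $n=3$ has to be left out.

The differentiable theory is now well developed. Farb and Shalen \cite{FS} studied analytic actions. Polterovich \cite{P} and Franks and Handel \cite{FH} treated area preserving diffeomorphisms of closed surfaces. Brown, Fisher and Hurtado \cite{BFH} proved the conjecture for $C^2$ actions in all dimensions; for $C^1$ actions see \cite{BDZ}. Lee and Miller \cite{LM} have recently settled the smooth volume preserving conjecture for general higher rank lattices. All of these proofs use differentiability.

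For homeomorphisms, the results on $SL(n,\Z)$ itself, such as those of Bridson and Vogtmann \cite{BV}, apply Smith theory to finite subgroups. They give nothing for a torsion free subgroup of finite index. Witte \cite{Wi} handled such subgroups in dimension one by showing that they cannot be ordered. There is no immediate extension to surfaces, since even the group of homeomorphisms of the disk fixing the boundary is not left orderable \cite{Hy}.

\begin{defn}
A group is \emph{almost simple} if all of its infinite normal subgroups have finite index.
\end{defn}

By Margulis \cite{Mar}, finite index subgroups of $SL(n,\Z)$, $n\ge3$, are almost simple. A \emph{surface of finite type} is a compact connected surface, possibly non-orientable or with boundary, from which finitely many interior points have been removed.

\begin{thm}\label{main}
Let $\G$ be an almost simple group which contains a copy of a finite index subgroup of $SL(4,\Z)$; for instance, a finite index subgroup of $SL(n,\Z)$ with $n\ge4$. Let $S$ be a surface of finite type other than $S^2$ and $\R P^2$. Then every homomorphism $\G\to\Homeo(S)$ has finite image. The same holds for $S^2$ and $\R P^2$ if the action has a finite orbit.
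\end{thm}

We do not know whether actions on $S^2$ and $\R P^2$ always have a finite orbit, so that part of the conjecture is not settled here. Nor does the method decide whether finite index subgroups of $SL(3,\Z)$ act on the plane.

From now on $\Gamma$ is a finite index subgroup of $SL(4,\Z)$. We use the following known results.
\begin{description}
\item[(F1)] Every action of a finite index subgroup of $SL(n,\Z)$, $n\ge3$, on the line or the circle has finite image \cite{Wi}. Hence its order preserving actions on totally ordered sets are trivial, and those on cyclically ordered sets have finite orbits.
\item[(F2)] Every element of $SL(4,\Z)$ is a product of a bounded number of powers of the elementary matrices $e_{ij}$ \cite{CK}. For each $m\geq1$ the matrices $e_{ij}^m$ generate a subgroup of finite index \cite{Ti}.
\item[(F3)] $H^2(\Gamma;\R)=0$ \cite{LS,BS}. Since $H_1(\Gamma;\Z)$ is finite, every central extension of $\Gamma$ by $\Z^r$ splits over a finite index subgroup.
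\item[(F4)] Every homomorphism from $\Gamma$ to the mapping class group of a closed oriented surface with finitely many marked points has finite image. As in \cite{FH}, this follows from almost simplicity, because solvable subgroups of the target are virtually abelian \cite{BLM}.
\item[(F5)] Let $\Omega$ be a complementary component of a non-degenerate continuum in $S^2$. A homeomorphism of $S^2$ preserving $\Omega$ acts on its circle of prime ends. If that action is trivial, it fixes the accessible points of $\partial\Omega$, and hence all of $\partial\Omega$ (see \cite{Mat}).
\item[(F6)] An orientation preserving homeomorphism of $S^2$ preserves each complementary component of any closed set which it fixes pointwise \cite{BK}.
\end{description}

By almost simplicity it is enough to prove Theorem~\ref{main} for $\Gamma$, and we may pass to finite index subgroups at will. Restrict the action to the interior of $S$, lift it to the orientation cover if necessary, and add a point at each end. This gives an action on a closed oriented surface. If the genus is positive then by (F4) we may assume that all elements are isotopic to the identity. The lifts to the universal cover which commute with the covering translations form a central extension of $\Gamma$, so by (F3) a finite index subgroup lifts to the plane. If the genus is zero there is a finite orbit, and we remove a fixed point of a finite index subgroup. \emph{It therefore suffices to treat actions on the plane.}

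Following Lifschitz and Morris \cite{LW}, who used bounded generation on the line, we reduce to the case that a unipotent subgroup $\Z^3$ has unbounded orbits. A half-space version of Birkhoff's lemma \cite{Bi}, in the spirit of Boyle and Lind \cite{BL}, then produces continua through infinity. The main work is to extract orders from these continua, which may be very wild, and to play them against Witte's theorem. The final step, lifting to the universal cover of a complementary component of the fixed set, is borrowed from \cite{FH}. For earlier uses of circular orders and prime ends in the study of planar groups see \cite{Ca,Mn}.

\section{Ordering the points of a continuum}

In this section and the next, $\Gamma$ acts on $S^2=\CC\cup\{\infty\}$, preserving orientation and fixing $\infty$. Points of $\CC$ are called \emph{finite}. Let $\pi\colon\R^2\to\CC\setminus\{0\}$ be the covering $\pi(x,y)=e^{y+ix}$, let $T(x,y)=(x+2\pi,y)$, and write $\tilde V=\pi^{-1}(V)$. Each $g\in\Gamma$ has lifts defined on some half-plane $y>t$, and the germs of these lifts form a central extension of $\Gamma$. By (F3) we may and do assume that lifts $\tilde g$ have been chosen so that, for each $g$ and $h$, $\widetilde{gh}=\tilde g\tilde h$ on some such half-plane.

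A \emph{branch} is a continuum in $S^2$ containing $\infty$ and at least one other point. If $X$ is a branch not containing $0$, then $\Omega(X)$ denotes the component of $S^2\setminus X$ containing $0$. A finite point of $X$ is \emph{exposed} if it lies in the closure of $\Omega(X)$.

An \emph{entry} to $u\in\R^2$ is a path from $y=+\infty$ to $u$ which is initially vertical. An \emph{exit} from $u$ is a path from $u$ to $y=-\infty$ which is eventually vertical. Let $\rho,\rho'$ be entries, each missing the endpoint of the other. Move their initial parts, far above the endpoints, so that $\rho$ starts to the left of $\rho'$, and let $\rho\cdot\rho'$ be the resulting algebraic intersection number. Exchanging the starting positions changes the count by one, so $\rho\cdot\rho'$ and $\rho'\cdot\rho$ cannot both vanish. Define $\mu\cdot\mu'$ for exits in the same way.

Two paths from top to bottom which have the same order at both ends have intersection number zero. So if $\rho,\mu$ are an entry and an exit for $u$, and $\rho',\mu'$ for $u'$, then
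\begin{equation}\label{dual}
\rho\cap\mu'=\rho'\cap\mu=\emptyset\quad\Longrightarrow\quad \rho\cdot\rho'=-\mu\cdot\mu'.
\end{equation}

Suppose that $E,E'$ are branches, and that $u,u'$ are lifts of points $q\in E\cap\Omega(E')$ and $q'\in E'\cap\Omega(E)$. Choose exits $\mu,\mu'$ lying over $\Omega(E')$ and $\Omega(E)$ respectively. Then choose entries $\rho,\rho'$ lying over neighborhoods of $E$ and $E'$ so small that \eqref{dual} applies, and set
\[
\nu(u,u')=\rho\cdot\rho'.
\]
By \eqref{dual} this is independent of the choices. It does not change when $E$ and $E'$ are enlarged, as long as it remains defined. We say that $u$ is \emph{left of} $u'$, and $u'$ is \emph{right of} $u$, if $\nu(u,u')=0$.

\begin{lemma}\label{exits}
Let $q_1,\dots,q_r$ be distinct exposed points of $X$, and let $D_i$ be small disjoint round disks centered at them. There are arcs from the $q_i$ to $0$, disjoint except at $0$, such that the $i$th consists of an arc in $D_i$ followed by an arc in $\Omega(X)$.
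\end{lemma}

\begin{proof}
Take a finite polygonal tree in $\Omega(X)$ which contains $0$ and meets every $D_i$. Join $q_i$ by a segment to a nearest point of the tree. The result is a larger tree in which the $q_i$ are leaves. The paths from these leaves to $0$ can be pushed apart within a small neighborhood of the original tree.
\end{proof}

Taking the arcs radial near $0$, their lifts are disjoint exits, which are totally ordered from left to right. Call exposed points $q,q'$ of $X$ \emph{separate} if there are branches $E,E'\subset X$ with $q\in E\setminus E'$ and $q'\in E'\setminus E$. In that case $\nu$ is defined for their lifts, and can be computed from these exits. This gives:

\begin{cor}\label{linear}
Given finitely many pairwise separate exposed points of $X$, there is a total order on their lifts such that $u<Tu$, and such that for lifts of different points $u<u'$ means that $u$ is left of $u'$. The relation does not depend on the branches in $X$ used to define it.
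\end{cor}

We also need to compare points which are not separate. Let $u,u'$ be lifts of exposed points of $X$. Say that $u$ \emph{blocks} $u'$ if for every closed disk $B$ about $u$ there is a neighborhood $V$ of $X$ such that every entry to $u'$ in $\tilde V$ meets $B$. Every point blocks itself. If $u$ blocks $u'\ne u$, then we may assume $u'\notin B$ and choose a disk $B'\subset\tilde V\setminus B$ about $u'$. Then
\begin{equation}\label{block}
\text{every entry in $\tilde V$ which misses $B$ also misses $B'$.}
\end{equation}
It follows that blocking is transitive.

Call $u,u'$ \emph{independent} if neither blocks the other. There are then disjoint disks $B,B'$ about them such that every $\tilde V$ contains an entry $\rho$ to $u$ missing $B'$ and an entry $\rho'$ to $u'$ missing $B$. Choose an exit from $u$ made of a path in $B$ followed by an \emph{outer part} lying over $\Omega(X)$, and similarly for $u'$. If $\tilde V$ misses both outer parts then \eqref{dual} applies, and we put $\nu(u,u')=\rho\cdot\rho'$. By \eqref{dual} this depends neither on the entries nor on the exits, and it is unchanged by shrinking the disks. Lifts of separate points are independent, and for them the two definitions agree. We use the word ``left'' as before.

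Write $u\preceq_Xu'$ if $u$ blocks $u'$, or if they are independent and $u$ is left of $u'$.

\begin{lemma}\label{preorder}
The relation $\preceq_X$ is a total preorder on the lifts of exposed points of $X$. Two lifts are equivalent exactly when each blocks the other.
\end{lemma}

\begin{proof}
By Lemma~\ref{exits}, ``left of'' is a total order on any finite set of pairwise independent lifts. This gives totality and the second assertion.

We claim that if $u$ blocks $v\neq u$, and $w$ is independent of both, then $\nu(u,w)=\nu(v,w)$. Choose disks $B_u,B_v,B_w$ and exits suitable for computing both numbers, with $B_v$ so small that \eqref{block} holds for $B_u,B_v$. Choose $V_0$ so that $\tilde V_0$ misses the outer parts of the exits, and a closed disk $B\subset B_u\cap\tilde V_0$ about $u$. For small $V\subset V_0$, every entry to $v$ in $\tilde V$ meets $B$. Take entries in $\tilde V$: one, $\rho_v$, to $v$ missing $B_w$, and one, $\rho_w$, to $w$ missing $B_u\cup B_v$.

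Let $\eta$ be the part of $\rho_v$ after its last visit to $B$. Then $\rho_w$ misses $\eta$, since otherwise we could follow $\rho_w$ and then $\eta$ to reach $v$ without meeting $B$. Replacing $\eta$ by a segment in $B$ ending at $u$ gives an entry $\rho_u$ in $\tilde V_0$ which misses $B_w$, and $\rho_u\cdot\rho_w=\rho_v\cdot\rho_w$. This proves the claim.

Now let $u\preceq_Xv\preceq_Xw$ be distinct. We may assume that $u$ does not block $w$, so the two given relations are not both blockings. If exactly one is a blocking, then $w$ does not block $u$, by transitivity of blocking, and the claim shows that $u$ is left of $w$. If neither is, then $w$ does not block $u$, because the claim would put $u$ and $w$ on the same side of $v$. So the three are pairwise independent, and again $u$ is left of $w$.
\end{proof}

\begin{remark}\label{natural}
If $X$ is enlarged and the points remain exposed, then independent lifts remain independent, with the same $\nu$. Moreover all of these notions are natural. Fix $f\in\Gamma$. If the branches involved lie close enough to $\infty$, then $f\Omega(X)=\Omega(fX)$, and $\tilde f$ carries entries near $X$ to entries near $fX$, after their initial parts are straightened. It preserves intersection numbers and the order at $y=+\infty$. Hence it preserves blocking and $\nu$.
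\end{remark}

\begin{prop}\label{invariant}
Let $P\subset\Gamma$ be a finitely generated subgroup all of whose order preserving actions on totally ordered sets are trivial. Let $P_j$ be the ball of radius $j$ for a finite symmetric generating set. There are $R\ge1$ and a neighborhood $\mathcal N$ of $\infty$ with the following property. If $E\subset\mathcal N$ is a branch and every finite point of $\bigcup_{g\in P_R}gE$ is exposed, then $E$ is $P$-invariant.
\end{prop}

\begin{proof}
The only left invariant total preorder on $P$ is the trivial one. By compactness there is $k$ such that the following holds: if a total preorder on $P_k$ satisfies $g\preceq h\Leftrightarrow fg\preceq fh$ whenever $g,h,fg,fh\in P_k$, then every generator is equivalent to the identity. Put $R=k+4k(|P_k|^2+1)$. Take $\mathcal N$ so small that Remark~\ref{natural} and the identities $\widetilde{gh}=\tilde g\tilde h$ are valid for the finitely many elements used below.

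Let $u$ be a lift of a finite point $q\in E$, and put $X_j=\bigcup_{g\in P_j}gE$. As $j$ increases from $k$ to $R$, the blocking relation on the points $\tilde gu$, $g\in P_k$, can only shrink. So for some $j$ it is the same for $X_{j-2k}$ and $X_{j+2k}$. By Remark~\ref{natural}, every branch between these two defines the same preorder on these points. This applies to $fX_j$ for all $f\in P_{2k}$. By naturality, the preorder which $\preceq_{X_j}$ induces on $P_k$ has the invariance property above.

Hence $\tilde su$ blocks $u$ for every generator $s$. There are entries to $u$ over every neighborhood of $E$, so $sq\in E$. As $q$ was arbitrary, $sE\subset E$.
\end{proof}

\section{Unbounded orbits of $\Z^3$}

Let $\Lambda$ be the intersection of $\Gamma$ with the upper left $SL(3,\Z)$, and $A$ its intersection with $\langle e_{14},e_{24},e_{34}\rangle$. We write $A$ additively, regard it as a lattice in $\R^3$, and fix a basis for it. Conjugation by $g\in\Lambda$ is the linear action $a\mapsto g\cdot a$. For $X\subset S^2$, the symbol $agX$ means $a(g(X))$. For a covector $\tau$ we write $H_\tau=\{\tau>0\}$ and $(g\tau)(a)=\tau(g^{-1}\cdot a)$.

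\begin{prop}\label{trapped}
Let $K_0\subset\CC$ be a bounded open disk which meets its images under the basis of $A$. Suppose that $AK_0$ is unbounded, and let $Y$ be its closure in $S^2$. Then for every bounded open disk $K$ there is a branch $E\subset Y$ such that $aE\cap K=\emptyset$ for all $a\in A$.
\end{prop}

The proof needs some terminology and three lemmas. A \emph{cone} is a non-empty open convex cone. A statement holds for \emph{deep} $a\in C$ if it holds for all lattice points of $C$ far enough from its boundary. By convexity, two deep points are joined by a lattice path of almost equally deep points, and two such paths differ by unit squares of almost equally deep points. In particular, anything which is unchanged by steps along basis vectors takes the same value at all deep points.

A compact set $X\subset S^2$ is \emph{$C$-stable} if each neighborhood of $\infty$ contains $aX$ for deep $a\in C$. Let $F(C)$ be the set of finite points which have a $C$-stable neighborhood. It is open and $A$-invariant, and $gF(C)=F(gC)$.

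If $X$ is a $C$-stable branch, then $X^*=(-a)(S^2\setminus\Omega(aX))$ is the same for all deep $a$. It is a $C$-stable branch with connected complement. The finite points of its interior lie in $F(C)$. Therefore
\begin{equation}\label{julia}
x\in (X\cap\CC)\setminus F(C)\ \Longrightarrow\ \text{$ax$ is exposed in $aX$ for deep $a\in C$.}
\end{equation}

Let $\{q\}$ be $C$-stable, with $q$ finite. A \emph{track} of $q$ is a choice of lift $u(a)$ of $aq$, for deep $a\in C$, such that for each $s\in A$ we have $\tilde su(a)=u(a+s)$ for deep $a$. Tracks exist because the lifts of the basis elements commute near $y=+\infty$, and two tracks of $q$ differ by a power of $T$. For $g\in\Lambda$, the formula $u_g(a)=\tilde g\,u(g^{-1}\cdot a)$ defines a track of $gq$ on $gC$. For fixed $f\in\Lambda$ and deep $a$ we have $\tilde fu_g(a)=u_{fg}(f\cdot a)$.

\begin{lemma}\label{dichotomy}
If the conclusion of Proposition~\ref{trapped} fails, there are a covector $\tau\ne0$ and an $H_\tau$-stable branch $E$ satisfying one of the following.
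\begin{description}
\item[(a)] $E$ misses $F(C)$ for every cone $C\subset H_\tau$.
\item[(b)] For some cone $C\subset H_\tau$, any two finite points of $E$ lie in a $C$-stable continuum contained in $\CC$.
\end{description}
\end{lemma}

\begin{proof}
Fix $K$ such that every branch in $Y$ has an $A$-translate meeting $K$. The continuum $Y$ contains branches $E^i$ shrinking to $\infty$. Let $a_i$ have least Euclidean norm subject to $a_iE^i\cap K\neq\emptyset$. Then $|a_i|\to\infty$. Pass to a subsequence so that $-a_i/|a_i|\to v$ and $a_iE^i$ converges in the Hausdorff metric. Put $\tau=\langle v,\cdot\rangle$. If $\tau(a)>0$ then $|a_i+a|<|a_i|$ for large $i$. So the limit belongs to the family
\[
\mathcal S=\{\text{branches }E\subset Y:\ E\cap\overline K\ne\emptyset,\ \ aE\cap K=\emptyset\text{ whenever }\tau(a)\ge1\},
\]
which is compact. Every $E\in\mathcal S$ is $H_\tau$-stable. Otherwise some sequence $b_iE$ with $\tau(b_i)\to\infty$ would converge to a branch in $Y$ all of whose translates miss $K$. Conversely, every $H_\tau$-stable branch $E\subset Y$ has a translate in $\mathcal S$: among those $a$ with $aE\cap K\ne\emptyset$, take one for which $\tau(a)$ is within $1/2$ of its supremum.

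List the rational simplicial cones in $H_\tau$ as $C_1,C_2,\dots$, and start with any $E_0\in\mathcal S$. If $E_{k-1}\setminus F(C_k)$ contains a branch, let $E_k\in\mathcal S$ be a translate of that branch. Then $E_k$ misses $F(C_1),\dots,F(C_k)$. If the process never stops, any limit of the $E_k$ satisfies (a).

If it stops at step $k$, put $C=C_k$ and let $E$ be the closure of a component of $E_{k-1}\cap\CC$. This is a branch, $E\cap\CC$ is connected, and the compact set $J=E\setminus F(C)$ contains no branch. Write $x\sim y$ if $x,y$ lie in a $C$-stable continuum in $\CC$. To prove (b) it suffices to show that the classes of this equivalence relation are open in $E\cap\CC$.

Openness is clear at points of $F(C)$. Let $x\in J$ be finite. Its component in $J$ does not contain $\infty$, so $x$ has a bounded open neighborhood $O$ with $\partial O\cap J=\emptyset$. Let $x_i\to x$ in $E\cap O$. The component of $x_i$ in $E\cap\overline O$ contains a point $y_i\in\partial O$. Along a subsequence, these components converge to a continuum in $E\cap\overline O$ containing $x$ and $y=\lim y_i$. Since $y\in F(C)$, we get $x_i\sim y_i\sim y\sim x$ for large $i$.
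\end{proof}

The next lemma is what Witte's proof \cite{Wi} actually shows. Call a total order on a set $W\subset\Lambda$ \emph{invariant} if $g<h$ implies $fg<fh$ whenever $g,h,fg,fh\in W$.

\begin{lemma}\label{witte}
There is a finite set $W\subset\Lambda$, consisting of matrices with all diagonal entries equal to $1$, which has no invariant total order.
\end{lemma}

\begin{proof}
Each of the six orderings of the coordinates defines a unitriangular subgroup of $\Lambda$. If the lemma were false, compactness would give a total order on the union of these subgroups which is left invariant on each. Write $z\ll x$ if every power of $z$ is less than $\max(x,x^{-1})$. This relation is transitive and irreflexive. By Witte's lemma on ordered Heisenberg groups, if $z\neq1$ commutes with $x$ and $y$, and $[x,y]$ is a non-zero power of $z$, then $z\ll x$ or $z\ll y$. Choose $m$ so that the six matrices $e_{ij}^m$ lie in $\Lambda$. None of them can be maximal for $\ll$ among the six, which is absurd.
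\end{proof}

We fix such a set $W$.

\begin{lemma}\label{position}
Let $\tau\ne0$ and $\tau'$ be covectors, and $M\subset H_\tau$ a cone. After replacing $\tau,\tau',M$ by their images under one element of $\Lambda$, the following hold.
\begin{description}
\item[(1)] $h\tau\notin\operatorname{span}(g\tau,g\tau')$ for distinct $g,h\in W$.
\item[(2)] There are vectors $e$ and $v_g$, $g\in W$, such that $e$, $v_g$ and $v_g-v_h$ lie in $gM$ for all distinct $g,h\in W$.
\end{description}
\end{lemma}

\begin{proof}
We use the standard fact that $\Lambda$ acts minimally on the flag manifold. Take $\gamma\in\Lambda$ with three distinct positive eigenvalues. We may assume that $M$ contains an eigenvector for the smallest one. There is then a covector $\theta$ such that each compact subset of $H_\theta$ lies in $\gamma^nM$ for large $n$. The direction of $\gamma^n\tau$ tends to that of $\theta$. Take a plane of covectors containing $\tau$ and $\tau'$. Along a subsequence its images under $\gamma^n$ converge to a plane $\Pi\ni\theta$.

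Let $e_1$ be the first coordinate vector. Consider the flags $(\R\theta,\Pi)$ such that the numbers $(g\theta)(e_1)$, $g\in W$, are non-zero and of one sign, and $g^{-1}h\theta\notin\Pi$ for distinct $g,h\in W$. They form an open set. It is non-empty: take $\theta$ generic near the first coordinate function, and $\Pi$ generic through $\theta$. Composing with one further element of $\Lambda$, we may assume that our limit flag lies in this set. Then (1) holds for large $n$. Let $e=\pm e_1$, with the sign that makes $(g\theta)(e)>0$, and let $v_g$ be the unit vector on which $g\theta$ is largest. The vectors in (2) lie in $gH_\theta$, and hence in $g\gamma^nM$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{trapped}]
Suppose that the conclusion fails, and take $E$ and $\tau$ from Lemma~\ref{dichotomy}. We shall construct an invariant total order on $W$. We are free to replace $E$, and all data attached to it, by their images under an element of $\Lambda$. If (a) holds, fix a finite point $q\in E$. There are three cases.
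\begin{description}
\item[I.] (a) holds, and $q\in gE$ implies that $g\tau$ is proportional to $\tau$, for $g\in\Lambda$.
\item[II.] (a) holds, and $q$ lies on an $H_{\tau'}$-stable branch $E'$ with $\tau'$ not proportional to $\tau$.
\item[III.] (b) holds, for a cone $C$.
\end{description}
In the first two cases put $C=H_\tau$. In the third, replace $E$ by $E^*$. This preserves (b), because a shortest segment from a finite point of $E^*$ to $E$ lies in $E^*$. Then let $q$ be a finite point of $E$ accessible from $S^2\setminus E$. In all cases let $u$ be a track of $q$ on $C$.

\medskip\noindent\emph{Case I.}
Apply Lemma~\ref{position} with $M=C$ and $\tau'=\tau$. For distinct $g,h\in W$ we have $gq\notin hE$. By \eqref{julia}, for deep $a\in gC\cap hC$ the points $agq$ and $ahq$ are separate exposed points of $agE\cup ahE$. Declare $g<h$ if $u_g(a)$ is left of $u_h(a)$. By naturality this does not depend on $a$ and is invariant. All the cones $gC$ contain $e$, so we may use one $a$ for the whole of $W$. Then \eqref{julia} and Corollary~\ref{linear} show that $<$ is a total order. This contradicts Lemma~\ref{witte}.

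\medskip
In the other two cases we move the points $gq$ by different elements of $A$, so that each lies off the other branches. We then show that the order does not depend on the elements used.

\medskip\noindent\emph{Step 1: signs.}
We attach a sign to each deep vector $s$ of a cone $M_0\subset C$.

In Case II let $M_0=\{\tau>0>\tau'\}$ and $C'=H_\tau\cap H_{\tau'}$. For deep $s\in M_0$ we have $q\in E'\setminus sE$ and $sq\in sE\setminus E'$. The branch $X=E\cup E'\cup sE$ is $C'$-stable. So for deep $a\in C'$ the points $aq$ and $(a+s)q$ are separate exposed points of $aX$. Call $s$ positive if $u(a)$ is left of $u(a+s)$, and negative otherwise. By naturality this does not depend on $a$.

In Case III let $M_0=C$. First note that if $Q\subset\CC$ is a $C$-stable continuum, then $aQ$ does not separate $0$ from $\infty$ for deep $a$. Indeed, this property is the same for all deep $a$. By Lemma~\ref{position}(2) there is $k\in\Lambda$ with $C\cap(-kC)\ne\emptyset$. For $a$ deep in this cone, $aQ$ misses the branch $kE$ and also a fixed path from $0$ to $kE$. So $aQ$ lifts homeomorphically to $\R^2$, and a track of one point of $Q$ determines a track of any other.

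If $E$ and $sE$ have a finite point in common, put $X=E$ and $x=y=q$. If not, then $X=E\cup sE$ has connected complement, by Janiszewski's theorem; choose finite points $x\in E$ and $y\in sE$ accessible from that complement. In either event, (b) provides $C$-stable continua $Q\ni q,x$ and $Q'\ni sq,y$ in $\CC$. Transfer the track $u$ along $Q$ to a track $u'$ of $x$. Transfer the track $a\mapsto u(a+s)$ along $Q'$ to a track $u''$ of $y$. If $x=y$, call $s$ positive when $u''=T^ju'$ with $j\ge0$. If $x\ne y$, call $s$ positive when $u'(a)$ is left of $u''(a)$ for deep $a$. Otherwise call $s$ negative.

Among five such vectors in general position, three have the same sign. Call them $s_1,s_2,s_3$. The two signs are handled symmetrically, so assume that they are positive. Let $M$ be the open cone which they span. Choose $n\geq1$ with $nA\subset\Z s_1+\Z s_2+\Z s_3$. Now apply Lemma~\ref{position} to $M$, taking $\tau'=\tau$ in Case III.

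\medskip\noindent\emph{Step 2: comparison.}
For distinct $g,h\in W$ let
\[
D_{g,h}=\{(a,b):\ a,\ a-b\in gC,\quad b,\ b-a\in hC\}\subset\R^6.
\]
This is a cone containing $(v_g,v_h)$. Let $Z,Z'$ be $C$-stable branches and $L\subset\CC$ a compact set. For deep $(a,b)\in D_{g,h}$ the following hold, as do the statements with the roles of $g$ and $h$ exchanged.
\begin{description}
\item[(i)] $agL\subset\Omega(bhZ')$.
\item[(ii)] If $Z$ has connected complement and $z$ is a given finite point of $Z$ accessible from that complement, then $agz$ is exposed in $agZ\cup bhZ'$.
\end{description}

For (i), take a disk $B\supset gL\cup\{0\}$ which meets its images under the basis of $A$. If $a'$ is within a bounded distance of the segment $[0,a]$, then $b-a'$ is deep in $hC$ by convexity, so $a'B$ misses $bhZ'$. A chain of such disks joins $agL$ to $0$.

For (ii), fix such a disk $B$ and then a sufficiently deep $a_0\in gC$. Join $gz$ to the point $(-a_0)(0)$ by an arc which otherwise misses $gZ$. Apply $a$ to this arc, and continue to $0$ through disks $a'B$ with $a'$ following the segment from $a-a_0$ to $0$. For these $a'$ the vector $a-a'$ stays near $[a_0,a]$, so the disks miss $agZ$. The arc and the disks miss $bhZ'$, as in (i). The path does not depend on $(h,b)$, so it avoids several such branches at once.

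By (i), $\nu(u_g(a),u_h(b))$ is defined for deep $(a,b)$, using the branches $agE$ and $bhE$. By naturality it is unchanged when a basis vector of $A$ is added to both $a$ and $b$. We may therefore add to both any lattice vector of $gC\cap hC$.

Suppose we are given lattice vectors $a_g$, for $g$ in a subset of $W$, with every pair $(a_g,a_h)$ deep in $D_{g,h}$. Then ``left of'' totally orders the points $u_g(a_g)$. This follows from Corollary~\ref{linear} once the points are known to be exposed in the union of their branches. In Case III that is (ii). In Case II it follows from \eqref{julia}, after adding to every $a_g$ the same deep vector of $\bigcap_{g\in W}gC$.

\medskip\noindent\emph{Step 3: monotonicity.}
We claim that for each $s\in M\cap nA$ and deep $(a,b)\in D_{g,h}$,
\begin{equation}\label{monotone}
u_h(b)\text{ is left of }u_g(a)\ \Longrightarrow\ u_h(b)\text{ is left of }u_g(a+g\cdot s).
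\end{equation}
Since $s$ is a sum of copies of the $s_i$, it suffices to treat $s=s_i$. We use the notation of Step 1.

In Case II the covectors $g\tau,g\tau',h\tau$ are linearly independent, so $gC'\cap hC\ne\emptyset$. Add a very deep vector of this cone to $a$ and $b$. By \eqref{julia}, the three points in \eqref{monotone} then lie over pairwise separate exposed points of $agX\cup bhE$. Since $s$ is positive, $u_g(a)$ is left of $u_g(a+g\cdot s)$. Corollary~\ref{linear} gives \eqref{monotone}.

In Case III, (i) allows us to enlarge the branch $agE$ to $ag(E\cup Q)$, and it shows that $agQ$ misses $bhE$. An entry to $u_g(a)$ can be prolonged, close to the lift of $agQ$, to an entry to $u'_g(a)$. This creates no new intersections with an entry to $u_h(b)$. The same applies to $Q'$, using the branch $ag(sE\cup Q'\cup X)$. Hence
\begin{align*}
\nu(u_h(b),u_g(a))&=\nu(u_h(b),u'_g(a)),\\
\nu(u_h(b),u_g(a+g\cdot s))&=\nu(u_h(b),u''_g(a)).
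\end{align*}
By (ii), the points $agx$, $agy$ and $bhq$ are exposed in $agX\cup bhE$, and those which are distinct are separate. As $s$ is positive, Corollary~\ref{linear} again gives \eqref{monotone}.

\medskip\noindent\emph{Step 4: the order on $W$.}
The cone $gM\cap(-hM)$ contains $v_g-v_h$. Let $s\in nA$ lie in it, and let $(a,b)$ be deep in $D_{g,h}$. If $u_h(b)$ is left of $u_g(a)$, then by \eqref{monotone} it is left of $u_g(a+s)$. If instead $u_g(a)$ is left of $u_h(b)$, then by \eqref{monotone} with $g$ and $h$ exchanged it is left of $u_h(b-s)$. Applying $\tilde s$, we find that $u_g(a+s)$ is left of $u_h(b)$. So adding $s$ to $a$ never changes the order of the two points.

Finitely many such $s$ generate $nA$, and the same argument applies to $b$. Thus the order of $u_g(a)$ and $u_h(b)$ is the same for all deep $(a,b)\in D_{g,h}\cap(nA)^2$. Declare $g<h$ if $u_g(a)$ is on the left. Taking $a_g\in nA$ near $tv_g$, for one large $t$, Step 2 shows that this is a total order on $W$. It is invariant by naturality, since $fD_{g,h}=D_{fg,fh}$ and $f\cdot nA=nA$. This contradicts Lemma~\ref{witte}.
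\end{proof}

\section{The proof of Theorem~\ref{main}}

\begin{prop}\label{finiteorbit}
Every action of $\Gamma$ on the plane by homeomorphisms has a finite orbit.
\end{prop}

\begin{proof}
Suppose not. Passing to a finite index subgroup, we may assume that the conventions of Section 2 hold and that $\Gamma$ is normal in $SL(4,\Z)$. Choose $m$ with $e_{14}^m\in\Gamma$. Call a subgroup \emph{bounded} if the orbit of every compact subset of $\CC$ under it is bounded.

The group $\Gamma$ is not bounded. If it were, the closure of the orbit of a large disk would be an invariant continuum in $\CC$. Apply (F1) and (F5) to its complementary component containing $\infty$. A finite index subgroup would fix the boundary of that component pointwise.

Write an element of $\Gamma$ as in (F2), divide each exponent by $m$, and move the remainders to the right. This expresses it as a product of boundedly many powers of elements from a fixed finite set of $SL(4,\Z)$-conjugates of $e_{14}^m$, times an element of a fixed finite subset of $\Gamma$. So one of these conjugates generates an unbounded group. After composing the action with an automorphism of $\Gamma$, we may assume that $A$ is unbounded.

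The group $P=\Lambda\ltimes A$ satisfies the hypothesis of Proposition~\ref{invariant}. Indeed $\Lambda$ acts trivially on any totally ordered set by (F1), its normal closure has finite index in $P$, and finite groups act trivially too. Take $R$ and $\mathcal N$ from that proposition. Choose $K_0$ as in Proposition~\ref{trapped}, so large that $0\in gK_0$ for all $g\in P_R$. Let $K$ be a bounded open disk containing $S^2\setminus\mathcal N$ and all $gK_0$ with $g\in P_{2R}$. Proposition~\ref{trapped} gives a branch $E\subset\overline{AK_0}$ whose $A$-translates all miss $K$.

Since $A$ is normal in $P$, the connected set $\bigcup_{g\in P_R}gAK_0$ is disjoint from $X=\bigcup_{g\in P_R}gE$. It contains $0$, and its closure contains $X$. So every finite point of $X$ is exposed, and $E$ is $P$-invariant. The domain $\Omega(E)$ contains $K$, so it is $P$-invariant as well, and its boundary is $E$. By (F1) a finite index subgroup of $\Lambda$ acts trivially on its prime ends. The normal closure of that subgroup has finite index in $P$, and by (F5) it fixes $E$ pointwise.

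Let $Q\subset\Gamma$ be the stabilizer of the hyperplane $x_4=0$. It contains $P$ with finite index. So $Z=QE\cap\CC$ is closed in $\CC$ and is fixed pointwise by a finite index subgroup $Q_0$ of $Q$. If $g\in\Gamma\setminus Q$, choose a rational basis in which the hyperplane and its image under $g$ are both coordinate hyperplanes. In that basis $\langle Q_0,gQ_0g^{-1}\rangle$ contains a non-trivial power of every elementary matrix. By (F2) it has finite index in $\Gamma$. As there are no finite orbits, $Z\cap gZ=\emptyset$.

A \emph{thread} of a closed set $Z'\subset\CC$ is a nested choice of an unbounded component of $Z'\cap\{|z|\ge t\}$ for each large $t$. The set $Z$ has a thread, because every branch contains arbitrarily small branches. The threads of the sets $gZ$ are permuted by $\Gamma$, with infinite orbits since $Q$ has infinite index. For large $t$, finitely many distinct threads are represented by disjoint closed connected subsets of $\{|z|\geq t\}$, each running from the circle $|z|=t$ to $\infty$. These sets have a cyclic order, which can be read from proper rays in disjoint connected neighborhoods of them. It does not depend on $t$ and is preserved by $\Gamma$. This contradicts (F1).
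\end{proof}

It remains to pass from a finite orbit to a finite image.

\begin{proof}[Proof of Theorem~\ref{main}]
By the reduction in the introduction, we may assume that $\Gamma$ acts on $S^2$, preserving orientation and fixing $\infty$.

We first arrange that every point with finite orbit is fixed. If there are at most two such points, pass to the subgroup fixing them. Otherwise pass to the subgroup fixing three of them, and let $F$ be any finite invariant set containing these three. The image of $\Gamma$ in the mapping class group of $(S^2,F)$ is finite by (F4). A class of finite order is represented by a conjugate of a rotation, so it is trivial if it fixes three marked points. Hence $\Gamma$ fixes $F$ pointwise. For the same reason, $\Gamma$ has trivial image in the mapping class group of $(S^2,F)$ for every finite $F\subset\Fix(\Gamma)$.

Suppose that the action is still non-trivial. Let $U$ be a component of $S^2\setminus\Fix(\Gamma)$. It is invariant by (F6), and it contains no finite orbit.

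We claim that every $g\in\Gamma$ induces an inner automorphism of $\pi_1(U)$. Fix a base point and a path in $U$ from it to its image, so that $g_*$ is defined. Given finitely many based loops, take a compact connected subsurface $\Sigma\subset U$ containing the loops, their images and the path. We may assume that no complementary disk of $\Sigma$ lies in $U$. Each such disk then contains a point of $\partial U\subset\Fix(\Gamma)$. Choose one in each, forming a set $F$. The inclusion $\Sigma\subset S^2\setminus F$ is a homotopy equivalence, and $g$ is isotopic to the identity relative to $F$. So $g_*$ agrees on the given loops with conjugation by a single element. If $\pi_1(U)$ is abelian, this proves the claim. Otherwise $\pi_1(U)$ is a non-abelian free group, and the conjugating element is unique as soon as two of the loops do not commute. So one element works for all loops, and the claim follows.

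The lifts of elements of $\Gamma$ to the universal cover of $U$ which commute with the covering translations therefore form a central extension of $\Gamma$, by $\Z$ or by the trivial group. By (F3) a finite index subgroup of $\Gamma$ lifts to an action on this cover, which is a plane. Proposition~\ref{finiteorbit} gives a finite orbit there. It projects to a point of $U$ with finite $\Gamma$-orbit, a contradiction.
\end{proof}

\end{document}
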